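\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{definition}[Theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\les}{\lesssim}

\title{Global solutions of focusing supercritical wave equations that do not scatter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct solutions of focusing energy-supercritical wave equations, with data in the critical Sobolev space, that exist for all positive times and blow up at infinity. This is done for the cubic equation in dimensions five to eight and for the quintic equation in dimension four. The data have finite energy and any prescribed finite regularity. The solutions concentrate on a closed string or membrane that rotates forever.
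\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this article is the long-time behaviour of real solutions of the focusing wave equation
\begin{equation}\label{NLW}
\Box u:=\partial_t^2u-\Delta u=|u|^{p-1}u,\qquad \vec u(0)=(u_0,u_1)\in\dot H^{s_p}\times\dot H^{s_p-1}(\R^d),
\end{equation}
where $\vec u=(u,\partial_tu)$ and
\[
a=\frac2{p-1},\qquad s_p=\frac d2-a .
\]
The rescaling $u\mapsto\lambda^{-a}u(t/\lambda,x/\lambda)$ preserves the equation and the norm of the data. We work in the energy-supercritical range $s_p>1$.

Camliyurt and Kenig \cite{CK} proved, for odd $d\ge7$ and odd $p$, that a radial solution whose critical norm stays bounded is global and scatters. Some hypothesis is needed, because solutions may blow up in finite time. It is natural to ask whether this is the only obstruction, that is, whether every global solution scatters. We show that the answer is no.

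\begin{Theorem}\label{main}
Let $p=3$ and $5\le d\le8$, or let $p=5$ and $d=4$. For every integer $s\ge d$ there are a solution
\[
\vec u\in C\big([0,\infty);H^{s+1}\times H^s(\R^d)\big)
\]
of \eqref{NLW}, bounded in $\dot H^1\times L^2$, and constants $c,R>0$ such that for all $t\ge0$
\[
\|u(t)\|_{\dot H^{s_p}}\ge ce^{ct},\qquad \int_{|x|\le R}|\nabla_{t,x}u(t,x)|^2\,dx\ge c .
\]
In particular, $u$ is global for positive times and scatters neither in the critical space nor in the energy space.
\end{Theorem}

The powers $5$ and $3$ are energy-critical in dimensions $n=3$ and $n=4$, where
\[
W(y)=\Big(\frac{\sqrt{n(n-2)}}{1+|y|^2}\Big)^{\frac{n-2}2}
\]
solves $-\Delta W=W^p$. Our solutions look like thin tubes with cross-section $W$ around a closed submanifold of codimension $n$. Such a tube tends to contract under its own tension, and we balance the tension by rotation.

\begin{definition}\label{orbit}
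Let $G\subset SO(d)$ be a compact connected group of dimension $k\ge1$, let $J$ be a skew-symmetric matrix commuting with $G$, and let $x_0\in\R^d$ have trivial stabilizer in $G$. The set
\[
\Sigma=\{(t,e^{tJ}gx_0):t\in\R,\ g\in G\}
\]
is a \emph{rotating minimal orbit} if it is timelike and has zero mean curvature in Minkowski space. Its codimension is $n=d-k$.
\end{definition}

The simplest example is the string $\{(t,\frac12e^{i(t+\theta)},\frac12e^{i(t-\theta)})\}\subset\R\times\mathbb C^2$. A point near $\Sigma$ is obtained by adding a normal vector $y\in\R^n$ to a point of $\Sigma$, whose time coordinate we call $\tau$ (see Section \ref{sec:coord}). With a cut-off $\chi$ equal to $1$ near $y=0$, we set
\begin{equation}\label{bubble}
\lambda=e^{-\tau},\qquad \cW=\chi(y)\,\lambda^{-a}W(y/\lambda).
\end{equation}

\begin{Theorem}\label{main2}
Let $\Sigma\subset\R^{1+d}$ be a rotating minimal orbit of codimension $n\in\{3,4\}$, and let $p=\frac{n+2}{n-2}$. For every integer $s\ge d$ there are a time $T$, a $G$-invariant solution $\vec u\in C([T,\infty);H^{s+1}\times H^s)$ of $\Box u=u^p$, and a free wave $u_L$ of finite energy such that
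\[
\|(u-\cW)(t)\|_{L^\infty}+\|\nabla_{t,x}(u-\cW-u_L)(t)\|_{L^2}\longrightarrow0\qquad\text{as }t\to\infty .
\]
\end{Theorem}

The pairs $(d,p)$ in Theorem \ref{main} are those for which we exhibit such an orbit. They include the cubic equations of \cite{DL} ($d=5$) and \cite{CK} ($d=7$). We make no claim about $d=3$ or about radial solutions, and we do not show that the data can be taken $C^\infty$ or compactly supported.

Scattering under a bound on the critical norm was first proved for defocusing supercritical equations, by Kenig and Merle \cite{KM}, Killip and Visan \cite{KV}, and Bulut \cite{B}. In the radial focusing case it is due to Duyckaerts, Kenig, and Merle \cite{DKM} for $d=3$ and to Dodson and Lawrie \cite{DL} for $d=5$, followed by \cite{CK}. Duyckaerts and Roy \cite{DR} showed, for radial solutions in three dimensions, that only three behaviours are possible: scattering, finite time blow-up, and global existence with critical norm tending to infinity. They asked whether the third one occurs. Duyckaerts and Yang \cite{DY} describe this question as completely open, and suggest that global solutions with sufficiently decaying data should scatter. The corresponding statement for the supercritical heat equation is a theorem of Souplet \cite{So}.

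The large global solutions of Krieger and Schlag \cite{KS} have data outside the critical space, and the solutions of Collot \cite{Co} and of Dai and Duyckaerts \cite{DD} blow up in finite time. To our knowledge, Theorem \ref{main} gives the first solutions of the third kind for a supercritical equation \eqref{NLW} in any dimension.

Several ideas in the proof come from earlier work. For the energy-critical equation, concentration of $W$ was obtained by Krieger, Schlag, and Tataru \cite{KST} in finite time and by Donninger and Krieger \cite{DK} in infinite time. The use of radiation to drive the scale appears in the work of Jendrej \cite{Je} and Pillai \cite{Pi}. Concentration on timelike minimal submanifolds, on finite time intervals and for equations with a small parameter, was proved in \cite{Jer,dPJM}. Lower-dimensional bubbles were used for supercritical elliptic and parabolic problems in \cite{dPMP,dPMWZ}. Rotating strings and membranes are familiar in physics, see for instance \cite{AHT}. We organize the matched asymptotic expansions on a blown-up space, in the manner of Hintz \cite{Hi}.

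\subsection{Overview of the proof of Theorem \ref{main}}
In Section \ref{sec:geom} we find the orbits and compute $\Box$ near them. Because $\Sigma$ is minimal, the error made by $\cW$ is smaller than $\cW^p$ by a factor $\lambda^2$ in the region $|y|\les\lambda$.

Section \ref{sec:cauchy} collects the estimates used far from $\Sigma$. In Section \ref{sec:approx} we improve the error to $O(\lambda^\alpha)$ for any $\alpha$, by solving in turn an elliptic problem on the scale $|y|\sim\lambda$ and a wave equation on the scale $1$. No modulation equations are solved: both $\Sigma$ and $\lambda$ are prescribed. The $n+1$ solvability conditions are met by adding free waves with prescribed value and normal derivatives on $\Sigma$.

In Section \ref{sec:linear} we prove an exponentially weighted estimate for the linearized operator. Its potential has size $\lambda^{-2}$, and it has an instability of rate $\lambda^{-1}$, but a fixed weight $e^{-Nt}$ suffices. Duality then gives a right inverse, and Section \ref{sec:proof} concludes by a fixed point argument.

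Throughout, \emph{invariant} means $G$-invariant. From Section \ref{sec:coord} on we assume the hypotheses of Theorem \ref{main2}, so that $a=\frac{n-2}2$ and $(p-1)a=2$.

\section{Rotating minimal orbits}\label{sec:geom}

\subsection{Examples}
Fix a basis $A_1,\dots,A_k$ of the Lie algebra of $G$. Let $v(x)$ be the $k$-dimensional volume spanned by $A_1x,\dots,A_kx$, and let $\ell(x)$ be the distance from $Jx$ to their span. The set $\Sigma$ is an orbit of the group $\R\times G$ of isometries generated by $G$ and
\[
K=\partial_t+Jx\cdot\nabla .
\]
The Gram determinant of the $k+1$ generators, for the metric $-dt^2+dx^2$, is $-v^2(1-\ell^2)$. This function is constant on orbits and proportional to the square of their volume density. So $\Sigma$ is timelike if and only if $\ell(x_0)<1$. By the first variation formula, as in \cite{HL}, it is then minimal if and only if
\begin{equation}\label{crit}
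x_0\text{ is a critical point of }v^2(1-\ell^2).
\end{equation}

\begin{Proposition}\label{examples}
Rotating minimal orbits exist for $(d,n)=(4,3)$, $(5,4)$, $(6,4)$, $(7,4)$ and $(8,4)$.
\end{Proposition}

\begin{proof}
Write $v^2(1-\ell^2)=(v\ell^{-k})^2\cdot\ell^{2k}(1-\ell^2)$. The function $v\ell^{-k}$ is homogeneous of degree zero. Suppose it has a local minimum on a ray where $G$ acts freely and $\ell>0$. At the point of this ray where $\ell^2=k/(k+1)$ both factors are critical, so \eqref{crit} holds. It remains to find such rays.

\emph{Dimensions $4,5,6$.} Let $G$ be the diagonal subgroup of $SU(k+1)$ acting on $\mathbb C^{k+1}$, and let $Jz=iz$. The action is free where all $z_j\ne0$. There $v\ell=c\prod|z_j|$ and $\ell=(k+1)(\sum|z_j|^{-2})^{-1/2}$, whence
\[
v\ell^{-k}=c'\prod|z_j|\,\Big(\sum|z_j|^{-2}\Big)^{\frac{k+1}2}.
\]
This is minimal when the $|z_j|$ are equal. The values $k=1,2$ give $(4,3)$ and $(6,4)$. Adding to the first example a line on which $G$ acts trivially and $J=0$ gives $(5,4)$.

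\emph{Dimension $7$.} Let the unit quaternions act on $\mathbb H\oplus\operatorname{Im}\mathbb H$ by $g(q,w)=(gq,gwg^{-1})$, and let $J(q,w)=(qi,0)$. The action is free where $q\neq0$, and by invariance we may take $q=r>0$. The tangent vectors to the $G$-orbit are $(r\xi,2\xi\times w)$ with $\xi\in\operatorname{Im}\mathbb H$. Hence
\[
v=r(r^2+4|w|^2),\qquad \ell^2=\frac{4r^2|i\times w|^2}{r^2+4|w|^2},\qquad v\ell^{-3}=\frac{(r^2+4|w|^2)^{5/2}}{8r^2|i\times w|^3}.
\]
The last expression is minimal when $w\perp i$ and $8|w|^2=3r^2$.

\emph{Dimension $8$.} Let $G=Sp(1)\times U(1)$ act on $\mathbb H^2$ by $(q_1,q_2)\mapsto(gq_1e^{-i\theta},gq_2)$, and let $J(q_1,q_2)=(0,q_2i)$. The action is free where $r_j=|q_j|>0$ for $j=1,2$. Put $e_j=q_jiq_j^{-1}$ and $b^2=r_1^2r_2^2/(r_1^2+r_2^2)$. The tangent vector with parameters $(\xi,\theta)$, plus $\sigma Jx$, has squared length
\[
r_1^2|\xi-\theta e_1|^2+r_2^2|\xi+\sigma e_2|^2=(r_1^2+r_2^2)|\xi'|^2+b^2|\theta e_1+\sigma e_2|^2,
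\]
where $\xi'-\xi$ is linear in $(\theta,\sigma)$. Thus $v=(r_1^2+r_2^2)^{3/2}b$ and $\ell=b|e_1\times e_2|$, and
\[
v\ell^{-4}=\Big(\frac{r_1^2+r_2^2}{r_1r_2}\Big)^3|e_1\times e_2|^{-4}
\]
is minimal when $r_1=r_2$ and $e_1\perp e_2$.
\end{proof}

\subsection{The wave operator near $\Sigma$}\label{sec:coord}
The normal space of $\Sigma$ at $(0,x_0)$ is spacelike, and we identify it isometrically with $\R^n$. The group $\R\times G$ acts properly, and it acts freely on $\Sigma$. Therefore
\[
(\tau,g,y)\longmapsto e^{\tau K}g\,\big((0,x_0)+y\big)
\]
is a diffeomorphism from $\R\times G\times\{|y|<\delta\}$ onto a tube $\cT_\delta$ around $\Sigma$, for small $\delta$. Invariant functions on the tube are functions of $(\tau,y)$, and $K=\partial_\tau$. The difference $t-\tau$ is a linear function of $y$. By equivariance, all derivatives of $\tau$ and $y$ with respect to $(t,x)$ are bounded. Below, the index $0$ refers to $\tau$ and Latin indices refer to $y$.

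\begin{Lemma}\label{coord}
On invariant functions $\Box=\omega^{-1}\partial_\mu(h^{\mu\nu}\partial_\nu)$, where $\omega$ and $h^{\mu\nu}=h^{\nu\mu}$ are smooth functions of $y$ and, with $h_0=(1-\ell(x_0)^2)^{-1}$,
\begin{equation}\label{coef}
\omega=1+O(|y|^2),\quad h^{00}=h_0+O(|y|),\quad h^{0j}=O(|y|),\quad h^{ij}=-\delta_{ij}+O(|y|^2).
\end{equation}
In particular $\Box=-\Delta_y+\mathcal D$, where $\mathcal D$ is a polynomial in the vector fields $\partial_\tau$ and $y_i\partial_{y_j}$ whose coefficients are smooth functions of $y$.
\end{Lemma}

\begin{proof}
Use the frame formed by $\partial_\tau$, the left-invariant fields on $G$, and the $\partial_{y_j}$. In this frame the metric depends only on $y$ and has the block form
\[
\begin{pmatrix}m(y)&O(|y|)\\O(|y|)&I_n\end{pmatrix},
\]
where $m(y)$ is the Gram matrix of the generators at $(0,x_0)+y$. By \eqref{crit}, its determinant is $\det m(0)+O(|y|^2)$. The inverse matrix has lower right block $I_n+O(|y|^2)$, off-diagonal blocks $O(|y|)$, and $(\tau,\tau)$ entry $-h_0+O(|y|)$. Let $\omega$ be the normalized volume density, and let $h^{\mu\nu}$ be $-\omega$ times the inverse metric. The formula for $\Box$ follows by writing its quadratic form for invariant functions.
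\end{proof}

We extend $\tau$ to all of $\R^{1+d}$ as $t+\chi_0(y)(\tau-t)$. Here $0\le\chi_0\le1$ has small support, equals $1$ near $0$, and is a logarithmic cut-off, so that $|y||\nabla\chi_0|$ is as small as we wish. The differential of the extension is a convex combination of the two timelike covectors $dt$ and $d\tau$, which have the same orientation, plus a small term. Keeping the name $\tau$, we obtain an invariant function with
\begin{equation}\label{time}
|\tau-t|\le C,\qquad \partial_t\tau-|\nabla_x\tau|\ge c>0 .
\end{equation}

We now fix $\delta$ so small that $\chi_0=1$ for $|y|<5\delta$ and that Lemma \ref{near} holds. The second condition involves only the coefficients in \eqref{coef}. In \eqref{bubble} we take $\chi\in C_c^\infty(|y|<2\delta)$ with $0\le\chi\le1$ and $\chi=1$ for $|y|\le\delta$. Finally, we fix $R\ge1$ with $\cT_{5\delta}\subset\{|x|<R\}$, and $T_0>0$ such that $2\lambda<\delta$ for $t\ge T_0$.

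\section{The Cauchy problem at infinity}\label{sec:cauchy}

\subsection{Strichartz estimates}
We use the advanced solution operator
\[
\Box^{-1}f(t)=\int_t^\infty\frac{\sin((t'-t)\sqrt{-\Delta})}{\sqrt{-\Delta}}f(t')\,dt' .
\]
Let $\Omega$ be one of the sets
\[
\Pi_\sigma=\{t\ge\sigma\},\qquad \Gamma_\sigma=\{t\ge\sigma,\ |x|\le R+t-\sigma\}.
\]
By finite speed of propagation, $\Box^{-1}f$ on $\Omega$ depends only on $f$ on $\Omega$. Define $q$ by $\frac1p+\frac dq=\frac d2-1$. Since $p\ge\frac{d+4}{d-2}$, we have
\begin{equation}\label{expo}
\frac1p+\frac{d-1}{2q}<\frac{d-1}4,\qquad \frac qp\le\frac{2d}{d+2}<2<q .
\end{equation}
With $\partial=\partial_{t,x}$, set
\[
\|\phi\|_{S^s(\Omega)}=\sum_{|\gamma|\le s}\|\partial^\gamma\phi\|_{L^p_tL^q_x(\Omega)},\qquad
\|f\|_{F^s(\Omega)}=\sum_{|\gamma|\le s}\|\partial^\gamma f\|_{L^1_t(L^2_x\cap L_x^{2d/(d+2)})(\Omega)} .
\]

\begin{Lemma}\label{strichartz}
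For $s\ge d$, and uniformly in $\Omega$,
\begin{gather}
\|\Box^{-1}f\|_{S^s(\Omega)}+\sum_{|\gamma|\le s+1}\|\partial^\gamma\Box^{-1}f\|_{L^\infty_tL^2_x(\Omega)}\les\|f\|_{F^s(\Omega)},\label{str}\\
\|\phi_1\cdots\phi_p\|_{F^s(\Omega)}\les\prod_{j}\|\phi_j\|_{S^s(\Omega)} .\label{prod}
\end{gather}
\end{Lemma}

\begin{proof}
By the first inequality in \eqref{expo}, the Strichartz estimate \cite{GV} gives
\[
\|\Box^{-1}f\|_{L^pL^q}+\|\partial\Box^{-1}f\|_{L^\infty L^2}\les\|f\|_{L^1L^2}.
\]
The embedding $L^{2d/(d+2)}\subset\dot H^{-1}$ bounds $\|\Box^{-1}f\|_{L^\infty L^2}$. Since $\Box^{-1}$ commutes with derivatives, \eqref{str} follows by applying these bounds to $\mathbf 1_\Omega\partial^\gamma f$.

For \eqref{prod}, use the Leibniz rule. In each term, all factors but one carry at most $s/2$ derivatives. These factors lie in $L^p_t(L^q\cap L^\infty)$ by the Sobolev embedding, whose constant is uniform on balls of radius at least $1$. So the term lies in $L^1_tL^r_x$ for $q/p\le r\le q$, which suffices by \eqref{expo}.
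\end{proof}

\subsection{Function spaces}
Let $\cF$ be the space of smooth invariant functions on $\Pi_0$ that lie in $F^s(\Pi_0)$ for all $s$. Let $\cS$ be the space of smooth invariant $\phi$ on $\Pi_0$ such that $\Box\phi\in\cF$ and $\partial^\gamma\phi\in L^pL^q\cap L^\infty L^2$ for all $\gamma$. By Lemma \ref{strichartz}, $\Box^{-1}$ maps $\cF$ into $\cS$, and a product of $p$ elements of $\cS$ lies in $\cF$. By the Sobolev embedding,
\begin{equation}\label{vanish}
\lim_{t\to\infty}\|\partial^\gamma\phi(t)\|_{L^\infty}=0\qquad\text{for all }\phi\in\cS\text{ and all }\gamma .
\end{equation}

\begin{definition}
A smooth invariant function $\phi$ on $\Gamma_0$, on $\Gamma_0\setminus\Sigma$, or on $\Gamma_0\setminus\cT_{2\delta}$ is a \emph{mode of order} $\alpha>0$ if $(K+\alpha)^L\phi=0$ for some $L$. It is \emph{of class} $\cS$ (or $\cF$) if it agrees on $\Gamma_0\setminus\cT_{2\delta}$ with an element of $\cS$ (or $\cF$).
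\end{definition}

Orders add when modes are multiplied. In the tube a mode has the form $\lambda^\alpha\sum_{l<L}\tau^l\phi_l(y)$, and we call the $\phi_l$ its \emph{coefficients}.

\begin{Lemma}\label{modes}
(a) A mode $f$ of order $\alpha$ and class $\cF$ satisfies $\|f\|_{F^s(\Gamma_\sigma\setminus\cT_{2\delta})}\les e^{-(\alpha-1)\sigma}$ for $\sigma\ge0$.

(b) If $f\in\cF$ is a mode of order $\alpha$ on $\Gamma_0$, then so is $\Box^{-1}f$.
\end{Lemma}

\begin{proof}
The equation $(K+\alpha)^Lf=0$ says that $e^{\alpha\sigma}f\circ e^{\sigma K}$ is a polynomial of degree less than $L$ in $\sigma\ge0$. By Lagrange interpolation, this is equivalent to
\[
e^{\alpha\sigma}f\circ e^{\sigma K}=\sum_{l<L}c_l(\sigma)\,f\circ e^{lK},
\]
where the $c_l$ are fixed polynomials of degree less than $L$. The map $e^{\sigma K}$ is a time translation composed with a rotation. It preserves the tubes, maps $\Gamma_0$ onto $\Gamma_\sigma$, and commutes with $\Box^{-1}$. Both assertions follow.
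\end{proof}

\section{Approximate solutions}\label{sec:approx}

\subsection{Asymptotic expansions}
For $m\in\mathbb Z$, let $\mathcal P^m$ be the space of finite sums of functions $|y|^m(\log|y|)^lb(y/|y|)$ with $b\in C^\infty(S^{n-1})$. Then
\begin{equation}\label{onto}
\Delta:\mathcal P^m\to\mathcal P^{m-2}\quad\text{is onto.}
\end{equation}
Indeed, with $\sigma=\log|y|$ this map is $\partial_\sigma^2+(2m+n-2)\partial_\sigma+\big(m(m+n-2)+\Delta_{S^{n-1}}\big)$, acting on polynomials in $\sigma$. On the kernel of the last bracket it is a nonzero differential operator in $\sigma$ with constant coefficients, hence onto. On the orthogonal complement it is inverted by a finite Neumann series.

Let $\cI^m$ be the space of smooth functions on $\R^n$ with an asymptotic expansion $\sum_{j\ge0}b_j$ at infinity, where $b_j\in\mathcal P^{m-j}$. Let $\cO^m$ be the space of smooth functions on $0<|y|<4\delta$ with an expansion $\sum_{j\geq0} b_j$ at the origin, where $b_j\in\mathcal P^{m+j}$. Expansions are required to hold after any number of differentiations. By Borel's lemma, every such formal series is the expansion of a function.

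To combine the two scales, we use polar coordinates in the half space of the variables $(\lambda,y)$:
\[
\rho=(\lambda^2+|y|^2)^{1/2},\qquad \kappa=\lambda/\rho,\qquad Y=y/\lambda .
\]
Let $\mathbb M$ be the part of $[0,\infty)_\rho\times\overline{S^n_+}$ where $|y|<4\delta$. It has the two boundary faces $\rho=0$ and $\kappa=0$. We write $f\in\cA^{\alpha,\beta}$ if, for every $M$, the function $\kappa^{-\alpha}\rho^{-\beta}f$ is a polynomial in $\log\kappa$ and $\log\rho$ with coefficients in $C^M(\mathbb M)$. The degree may depend on $M$, and $\beta-\alpha$ will always be an integer. Through $\lambda=e^{-\tau}$ we regard $f$ as a function on $\cT_{4\delta}$. Fix a smooth function $\vartheta(Y)$ equal to $0$ for $|Y|\le1$ and to $1$ for $|Y|\ge2$.

\begin{Lemma}\label{calculus}
(a) We have $\cA^{\alpha,\beta}\cA^{\alpha',\beta'}\subset\cA^{\alpha+\alpha',\beta+\beta'}$. The operators $\partial_\tau$, $\rho\partial_{y_j}$ and $\mathcal D$ preserve $\cA^{\alpha,\beta}$. If $f\in\cA^{\alpha,\beta}$, then on $\cT_{3\delta}\cap\Pi_{T_0}$
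\begin{equation}\label{size}
|\partial^\gamma f|\les\langle t\rangle^{C_\gamma}\lambda^\alpha\rho^{\beta-\alpha-|\gamma|}.
\end{equation}

(b) Every finite sum $f_{\rm in}=\lambda^\beta\sum\tau^lF_l(Y)$ with $F_l\in\cI^{\beta-\alpha}$ lies in $\cA^{\alpha,\beta}$. Every $f\in\cA^{\alpha,\beta}$ equals such a sum modulo $\cA^{\alpha,\beta+1}$.

(c) For every finite sum $f_{\rm out}=\lambda^\alpha\sum\tau^lf_l(y)$ with $f_l\in\cO^{\beta-\alpha}$, we have $\vartheta f_{\rm out}\in\cA^{\alpha,\beta}$. Every $f\in\cA^{\alpha,\beta}$ equals such a product modulo $\cA^{\alpha+1,\beta}$.
\end{Lemma}

\begin{proof}
The fields $\partial_\tau=-\lambda\partial_\lambda$ and $\rho\partial_{y_j}$ are smooth on $\mathbb M$ and tangent to both faces. This gives (a).

By Taylor's formula, $\cO^0$ consists of the functions that are, for every $M$, polynomials in $\log|y|$ with coefficients of class $C^M$ in $(|y|,y/|y|)$. Similarly, $\cI^0$ consists of the functions that are, for every $M$, polynomials in $\log\kappa$ with coefficients in $C^M(\overline{S^n_+})$, where $\kappa=\langle Y\rangle^{-1}$.

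For (b), use $\kappa^\alpha\rho^\beta=\lambda^\beta\langle Y\rangle^{\beta-\alpha}$ and $\log\rho=-\tau-\log\kappa$, and replace each coefficient by its value at $\rho=0$. The difference is $\rho$ times a function of class $C^{M-1}$. The resulting $f_{\rm in}$ does not depend on $M$, because it is determined by the behaviour of $f$ as $\lambda\to0$ with $Y$ fixed.

For (c), argue in the same way at the face $\kappa=0$. On the support of $\vartheta$, the variables $(\lambda/|y|,|y|,y/|y|)$ are smooth coordinates on $\mathbb M$, and $|y|/\rho$ is smooth and positive.
\end{proof}

Let $\cS^{\alpha,\beta}$ be the space of smooth invariant functions on $\Gamma_{T_0}$ that agree in $\cT_{4\delta}$ with an element of $\cA^{\alpha,\beta}$, and outside $\cT_{2\delta}$ with a finite sum of modes of class $\cS$ with orders in $\{\alpha,\alpha+1,\dots\}$. Define $\cF^{\alpha,\beta}$ in the same way, with modes of class $\cF$. A product of $p$ factors from spaces $\cS^{\alpha_j,\beta_j}$ lies in $\cF^{\sum\alpha_j,\sum\beta_j}$. Since $\lambda^{-a}W(Y)$ is a constant multiple of $\kappa^a\rho^{-a}$, we have $\cW\in\cS^{a,-a}$. We write
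\[
E(u)=\Box u-u^p,\qquad V=pW^{p-1},\qquad V_\lambda=\lambda^{-2}V(Y),\qquad \cL=-\Delta-V .
\]
The aim of this section is the following result.

\begin{Proposition}\label{approx}
There is $U_*\in\cI^{4-n}$ with the following property. For every $\alpha\in\{a,a+1,\dots\}$ there is $u_1\in\cS^{a,-a}$ such that
\[
E(u_1)\in\cF^{\alpha,\alpha},\qquad u_1-\cW-\chi\lambda^{2-a}U_*(Y)\in\cS^{a,3-a}.
\]
\end{Proposition}

\subsection{Step 1: the inner problem}

\begin{Lemma}\label{inner}
For every $F\in\cI^{-1}$ there is $U\in\cI^1$ with $\cL U=F$. If $F\in\cI^{-2}$ is even, we may take $U\in\cI^0$.
\end{Lemma}

\begin{proof}
We have $V=n(n+2)\langle Y\rangle^{-4}\in\cI^{-4}$. If $F\in\cI^m$, then \eqref{onto} lets us solve term by term at infinity. Borel's lemma gives $U'\in\cI^{m+2}$ such that $F'=F-\cL U'$ is a Schwartz function.

Under stereographic projection, $\cL$ is conformally equivalent to $-\Delta_{S^n}-n$. The kernel of this operator corresponds to the functions $Z_0=aW+Y\cdot\nabla W$ and $Z_j=\partial_jW$. Schwartz sources correspond to smooth functions on the sphere, and smooth solutions on the sphere correspond to elements of $\cI^{2-n}$. So every Schwartz function orthogonal to $Z_0,\dots,Z_n$ lies in $\cL\,\cI^{2-n}$.

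Solving term by term again, we find a radial $U^0\in\cI^0$ with leading term $1$, and functions $U^j=Y_jg(|Y|)\in\cI^1$ with leading term $Y_j$, such that all $\cL U^j$ are Schwartz. At infinity $Z_0\sim c_0|Y|^{2-n}$ and $Z_j\sim c_1Y_j|Y|^{-n}$, with $c_0c_1\ne0$. By Green's formula and symmetry, the matrix $\big(\int Z_i\,\cL U^j\big)_{0\le i,j\le n}$ is diagonal and invertible. Subtracting a combination of the $\cL U^j$ therefore makes $F'$ orthogonal to all $Z_i$. This proves the first assertion.

For the second assertion take the even part of the solution, which removes $U^1,\dots,U^n$.
\end{proof}

\subsection{Step 2: the outer problem}

\begin{Lemma}\label{jets}
Let $\alpha>0$ and let $b_0,\dots,b_n$ be real polynomials. There is a real mode $\Phi$ on $\Gamma_0$, of order $\alpha$ and class $\cS$, such that $\Box\Phi=0$ and
\[
\Phi(\tau,0)=e^{-\alpha\tau}b_0(\tau),\qquad \partial_{y_j}\Phi(\tau,0)=e^{-\alpha\tau}b_j(\tau)\quad(1\le j\le n).
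\]
\end{Lemma}

\begin{proof}
The field $Jx\cdot\nabla$ is skew-adjoint on the invariant spherical harmonics of each degree $l$. So these have a basis of functions $P$ with $Jx\cdot\nabla P=imP$ for some $m\in\R$. For such a $P$ and for $z\in\mathbb C$, put $\mu=z+im$, $r=|x|$, and
\begin{equation}\label{plane}
\Phi_z(t,x)=\int_{S^{d-1}}e^{-\mu(t-x\cdot\xi)}P(\xi)\,d\xi
=(2\pi)^{\frac d2}e^{-\mu t}(\mu r)^{1-\frac d2}I_{l+\frac d2-1}(\mu r)\,P(x/r).
\end{equation}
This is an invariant free wave, entire in $z$, and $K\Phi_z=-z\Phi_z$.

For $\operatorname{Re}z>0$, the function $\Phi_z$ and its $z$-derivatives agree on $\Gamma_0$ with (complex) elements of $\cS$. To see this, take a smooth $\eta$ that vanishes near $-\infty$ and equals $1$ on $[-R,\infty)$. In the integral, replace $e^{-\mu\sigma}$ by the Schwartz function $f(\sigma)=(-\mu)^{-d}\partial_\sigma^d(\eta(\sigma) e^{-\mu\sigma})$. This changes nothing on $\Gamma_0$. The new free wave has spatial Fourier transform bounded by $C\sum_\pm|\xi|^{1-d}|\hat f(\pm|\xi|)|$, which is bounded and rapidly decreasing. So the wave and all its derivatives lie in $L^\infty L^2$, and in $L^pL^q$ by the Strichartz estimate. The same applies to the $z$-derivatives.

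Let $r_0=|x_0|$ and $\xi_0=x_0/r_0$. Near $\xi_0$, invariant functions on $S^{d-1}$ are arbitrary functions on a slice of dimension $n-1$. Hence the map
\[
\mathcal J:P\longmapsto(P,\nabla_{S^{d-1}}P,\Delta_{S^{d-1}}P)(\xi_0)
\]
has rank $n+1$ on smooth invariant functions. Finite sums of invariant harmonics are dense among these in $C^2$. We can therefore choose basis elements $P_0,\dots,P_n$ on whose span $\mathcal J$ is injective. Let $\Phi_z^0,\dots,\Phi_z^n$ be the corresponding waves, and let $M(z)$ be the square matrix with columns $(\Phi_z^j,\nabla_y\Phi_z^j)$ evaluated at $\tau=0$, $y=0$.

We claim that $M(z)$ is invertible for large real $z$. Let $R_j(r)$ be the radial factor of $\Phi_z^j(0,\cdot)$. We use the classical expansion $I_\nu'(w)/I_\nu(w)=1-\frac1{2w}+\frac{4\nu^2-1}{8w^2}+O(w^{-3})$, valid for large $w$ with $|\arg w|\le\pi/4$, where also $I_\nu(w)\neq0$. It gives
\begin{equation}\label{logder}
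\frac{R_j'(r_0)}{R_j(r_0)}=c(z)+im_j+\frac{l_j(l_j+d-2)}{2zr_0^2}+O(z^{-2}),
\end{equation}
with $c(z)$ independent of $j$. Suppose that $\sum c_j\Phi_z^j/R_j(r_0)$ vanishes at $(0,x_0)$ together with its $y$-derivatives. By invariance and $K\Phi_z^j=-z\Phi_z^j$, its whole gradient vanishes there. So $P=\sum c_jP_j$ and $\nabla_{S^{d-1}}P$ vanish at $\xi_0$, and hence so does $Jx\cdot\nabla P=\sum im_jc_jP_j$. The radial derivative also vanishes, and \eqref{logder} then gives $|\Delta_{S^{d-1}}P(\xi_0)|\les z^{-1}\sum|c_j|$. Since $\mathcal J$ is injective on the span, all $c_j$ vanish when $z$ is large. This proves the claim.

It follows that $M(z)^{-1}$ is meromorphic. Choose a vector $\hat b(z)$ of polynomials in $(z-\alpha)^{-1}$ with $\operatorname{Res}_{z=\alpha}e^{-z\tau}\hat b(z)=e^{-\alpha\tau}(b_0,\dots,b_n)(\tau)$, and set
\[
\Phi=\operatorname{Re}\ \operatorname{Res}_{z=\alpha}\sum_j\big(M(z)^{-1}\hat b(z)\big)_j\,\Phi_z^j .
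\]
The residue is a finite combination of $z$-derivatives of the $\Phi_z^j$ at $z=\alpha$. So $\Phi$ is a mode of order $\alpha$ and class $\cS$, and it has the required value and derivatives at $y=0$.
\end{proof}

\begin{Lemma}\label{outer}
Let $f$ be a mode on $\Gamma_0\setminus\Sigma$ of order $\alpha$ and class $\cF$, with coefficients in $\cO^0$. There is a mode $\Phi$ on $\Gamma_0\setminus\Sigma$ of order $\alpha$ and class $\cS$, with coefficients in $\cO^2$, such that $\Box\Phi=f$.
\end{Lemma}

\begin{proof}
The operator $\mathcal D$ preserves the class of modes of order $\alpha$ with coefficients in $\cO^m$, and it does not raise their degree in $\tau$. By \eqref{onto} we can therefore solve $(-\Delta_y+\mathcal D)\Phi_1=f$ term by term at $y=0$. Borel's lemma and a cut-off give a mode $\Phi_1$, supported in $\cT_{2\delta}$ and with coefficients in $\cO^2$, such that $f-\Box\Phi_1$ vanishes to infinite order on $\Sigma$.

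Thus $f-\Box\Phi_1$ is the restriction to $\Gamma_0$ of some $f'\in\cF$. By Lemma \ref{modes}, $\Phi_2=\Box^{-1}f'\in\cS$ is a mode of order $\alpha$ on $\Gamma_0$. Lemma \ref{jets} gives a free mode $\Phi_3$ with the same value and $y$-derivatives on $\Sigma$. The coefficients of $\Phi_2-\Phi_3$ are smooth and $O(|y|^2)$, so they lie in $\cO^2$. Take $\Phi=\Phi_1+\Phi_2-\Phi_3$.
\end{proof}

\subsection{Step 3: the iteration}

\begin{proof}[Proof of Proposition \ref{approx}]
Suppose that $u-\cW\in\cS^{a,2-a}$ and $\alpha\in\{a,a+1,\dots\}$. We describe two ways of improving $u$.

\emph{Inner correction.} Assume that $E(u)\in\cF^{\alpha,\beta}$ with $\beta=\alpha-1$. Let $\lambda^\beta\sum\tau^lF_l(Y)$, with $F_l\in\cI^{-1}$, be its leading part from Lemma \ref{calculus}(b). Solve $\cL U_l=-F_l$ by Lemma \ref{inner}, and put
\[
\phi=\chi\lambda^{\beta+2}\sum\tau^lU_l(Y)\in\cS^{\alpha,\beta+2}.
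\]
The error does not change outside $\cT_{2\delta}$. In the tube,
\[
E(u+\phi)=\big[E(u)+(-\Delta_y-V_\lambda)\phi\big]+\mathcal D\phi-\big[(u+\phi)^p-u^p-V_\lambda\phi\big].
\]
The first bracket lies in $\cA^{\alpha,\beta+1}$; the cut-off contributes only terms supported in $\rho\ge\delta$, where the second index is irrelevant. Next, $\mathcal D\phi\in\cA^{\alpha,\beta+2}$. Both $u$ and $u+\phi$ equal $\lambda^{-a}W(Y)$ modulo $\cA^{a,2-a}$, so the last bracket is $\phi$ times an element of $\cA^{2,0}$. Hence $E(u+\phi)\in\cF^{\alpha,\beta+1}$.

\emph{Outer correction.} Assume that $E(u)\in\cF^{\alpha,\alpha}$. On $\cT_{4\delta}\setminus\cT_{2\delta}$, its leading part from Lemma \ref{calculus}(c) agrees with its mode of order $\alpha$, since both describe the leading behaviour as $\tau\to\infty$. Together they define a mode $f$ on $\Gamma_0\setminus\Sigma$, of class $\cF$ and with coefficients in $\cO^0$, such that $E(u)-\vartheta f\in\cF^{\alpha+1,\alpha}$. Here $\vartheta$ is extended by $1$ outside the tube. Take $\Phi$ from Lemma \ref{outer}, and put $\phi=-\vartheta\Phi\in\cS^{\alpha,\alpha+2}$. Then
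\[
E(u+\phi)=\big[E(u)-\vartheta f\big]-[\Box,\vartheta]\Phi-\big[(u+\phi)^p-u^p\big].
\]
The commutator lies in $\cA^{\alpha,\alpha}$ and is supported in $1\le|Y|\le2$, where the first index is irrelevant. The last bracket lies in $\cF^{\alpha+2,\alpha}$. Hence $E(u+\phi)\in\cF^{\alpha+1,\alpha}$.

We start from $u=\cW$. For $|y|<\delta$ we have $E(\cW)=\mathcal D\cW$, so $E(\cW)\in\cF^{a,-a}$. Its leading inner part is obtained by freezing the coefficients of $\mathcal D$ at $y=0$. It has the form $\lambda^{-a}F(Y)$, with no power of $\tau$, and $F\in\cI^{2-n}$ is even. By Lemma \ref{inner} there is $U_*\in\cI^{4-n}$ with $\cL U_*=-F$. The computation made for the inner correction applies with $\alpha=a$ and $\beta=-a$, and gives
\[
E\big(\cW+\chi\lambda^{2-a}U_*(Y)\big)\in\cF^{a,1-a}.
\]
This space is $\cF^{a,a}$ if $n=3$ and $\cF^{a,a-1}$ if $n=4$. We now alternate the two corrections, which leads through the spaces
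\[
\cF^{\alpha,\alpha-1}\to\cF^{\alpha,\alpha}\to\cF^{\alpha+1,\alpha}\to\cdots .
\]
Every correction after the first lies in $\cS^{a,3-a}$, and the proposition follows.
\end{proof}

\section{Weighted estimates for the linearized equation}\label{sec:linear}

\begin{Proposition}\label{linear}
For every $C_*>0$ there is $N_0$ with the following property. Let $N\ge N_0$ and let $T$ be sufficiently large, depending on $N$. Let $\mathsf V$ be a continuous real invariant function on $\Pi_T$ with $|\mathsf V-p\cW^{p-1}|\le C_*$. Then there is a linear map $\mathcal R$ from the invariant functions in $e^{-Nt}L^2(\Pi_T)$ to themselves such that
\[
(\Box-\mathsf V)\mathcal Rf=f\ \text{ in distributions on }t>T,\qquad \|e^{Nt}\mathcal Rf\|_{L^2(\Pi_T)}\le C\|e^{Nt}f\|_{L^2(\Pi_T)} .
\]
The constant $C$ does not depend on $T$.
\end{Proposition}

The main step takes place in the tube. In the next lemma, $w=e^{-2N\tau}$, the symbol $\|\cdot\|$ denotes the norm of $L^2(w\,d\tau\,dy)$, $\nabla=\nabla_y$, and
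\[
L_0=\partial_\mu(h^{\mu\nu}\partial_\nu)-V_\lambda .
\]

\begin{Lemma}\label{near}
If $\delta$ is small enough and $N\ge1/\delta$, then every real $\psi\in C_c^\infty(\{|y|<\delta,\ N\lambda<\delta\})$ satisfies
\[
\|\psi\|+\|\partial_\tau\psi\|+\big\||y|\nabla\psi\big\|\les N^{-1}\|L_0\psi\| .
\]
\end{Lemma}

\begin{proof}
Constants in this proof do not depend on $\delta$ or $N$. Like $-\Delta_{S^n}-n$, the operator $\cL$ has Morse index one. Let $-\nu^2$ be its negative eigenvalue and $\varphi$ a corresponding $L^2$-normalized eigenfunction, which decays exponentially. Put $\varphi_\lambda=\lambda^{-n/2}\varphi(y/\lambda)$ and $\zeta(\tau)=\int\psi\varphi_\lambda\,dy$, and define
\[
Q(\psi)=\iint w\big(|\nabla\psi|^2-V_\lambda\psi^2\big),\qquad Z^2=\nu^2\int w\lambda^{-2}\zeta^2\,d\tau,\qquad X^2=h_0\|\psi_\tau\|^2+Q(\psi)+2Z^2 .
\]
Since $Q(\psi)\ge-Z^2$, each of $\|\psi_\tau\|^2$, $Z^2$ and $|Q(\psi)|$ is at most $X^2$.

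\emph{Step 1.} We claim that
\begin{equation}\label{st1}
\|\psi\|+\big\||y|\nabla\psi\big\|\les\delta X .
\end{equation}
Integration by parts gives $N\|\psi\|^2=\iint w\psi\psi_\tau$, so $\|\psi\|\le\delta X$. Let $\eta=(1-|y|^2/4\delta^2)^{1/2}$. On the support of $\psi$ we have $|\Delta\eta|\les\delta^{-2}$, and $|y|^2V_\lambda\les1$. Therefore
\[
Q(\eta\psi)=Q(\psi)-\frac1{4\delta^2}\big\||y|\nabla\psi\big\|^2+O(\delta^{-2}\|\psi\|^2).
\]
On the other hand, $\int\eta\psi\varphi_\lambda\,dy=\zeta+O(\lambda^2\delta^{-2}\|\psi\|_{L^2_y})$ and $\lambda\le\delta$, so
\[
Q(\eta\psi)\ge-2Z^2-C\delta^{-2}\|\psi\|^2 .
\]
The last two displays give \eqref{st1}.

\emph{Step 2.} We claim that
\begin{equation}\label{st2}
Z^2\les\delta X\big(X+N^{-1}\|L_0\psi\|\big).
\end{equation}
Write $L_0\psi=\partial_\tau\pi^0+\partial_j\pi^j+(-\Delta-V_\lambda)\psi$, where $\pi^0=h^{0\mu}\partial_\mu\psi$ and $\pi^j=h^{j\mu}\partial_\mu\psi+\partial_j\psi$. By \eqref{coef} and \eqref{st1},
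\[
\|\pi^0-h_0\psi_\tau\|\les\delta X,\qquad \big\||y|^{-1}\pi^j\big\|\les X .
\]
Multiply $L_0\psi$ by $w\zeta\varphi_\lambda$ and integrate by parts. This gives
\[
Z^2+\iint w\zeta'\pi^0\varphi_\lambda=\iint w\zeta\Big(2N\pi^0\varphi_\lambda-\pi^0\partial_\tau\varphi_\lambda-\pi^j\partial_j\varphi_\lambda-\varphi_\lambda L_0\psi\Big).
\]
The functions $\partial_\tau\varphi_\lambda$ and $|y|\nabla\varphi_\lambda$ are bounded in $L^2_y$, and $(\int w\zeta^2)^{1/2}\les\delta N^{-1}Z$ because $N\lambda<\delta$. So the right side is bounded by the right side of \eqref{st2}. On the left,
\[
\int\pi^0\varphi_\lambda\,dy=h_0\zeta'+e,\qquad e=\int\big((\pi^0-h_0\psi_\tau)\varphi_\lambda-h_0\psi\,\partial_\tau\varphi_\lambda\big)dy,
\]
and $\int we^2\,d\tau\les\delta^2X^2$. Hence the second term on the left is at least $-C\delta^2X^2$. This proves \eqref{st2}.

\emph{Step 3.} We use the vector field $S=\partial_\tau-y\cdot\nabla$, which follows the concentration. It has divergence $-n$, and $SV_\lambda=2V_\lambda$. Integration by parts gives
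\begin{align*}
2\iint w\,L_0\psi\,S\psi={}&2N\iint w\big(2\pi^0S\psi-h^{\mu\nu}\psi_\mu\psi_\nu-V_\lambda\psi^2\big)\\
&+\iint w\big(2h^{j\mu}\psi_j\psi_\mu+(Sh^{\mu\nu}-nh^{\mu\nu})\psi_\mu\psi_\nu+(2-n)V_\lambda\psi^2\big).
\end{align*}
By \eqref{coef} and \eqref{st1}, the first integral on the right is $h_0\|\psi_\tau\|^2+Q(\psi)+O(\delta X^2)$. The second is $(n-2)Q(\psi)+O(X^2)$, and hence $O(X^2)$. Since $\|S\psi\|\les X$ and $N^{-1}\le\delta$, we obtain
\[
h_0\|\psi_\tau\|^2+Q(\psi)\les\delta X^2+N^{-1}X\|L_0\psi\| .
\]
Together with \eqref{st2}, this gives $X\les\delta X+N^{-1}\|L_0\psi\|$. For small $\delta$ we conclude that $X\les N^{-1}\|L_0\psi\|$, and the lemma follows from \eqref{st1}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
Now let $\|\cdot\|$ be the norm of $L^2(w\,dt\,dx)$. For invariant functions in the tube it is equivalent to the previous norm, uniformly in $N$. For real $\psi\in C_c^\infty(\R^{1+d})$,
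\[
\iint w\,\Box\psi\,\psi_t=N\iint w\big(\tau_t|\nabla_{t,x}\psi|^2-2\psi_t\nabla_x\tau\cdot\nabla_x\psi\big),\qquad
\iint w\psi\psi_t=N\iint w\tau_t\psi^2 .
\]
By \eqref{time}, for $N\ge1$ this gives
\begin{equation}\label{far}
\|\psi\|+\|\nabla_{t,x}\psi\|\les N^{-1}\|\Box\psi\| .
\end{equation}

Let $L=\Box-\mathsf V$, and let $\psi\in C_c^\infty(t>T)$ be invariant, where $T$ is so large that $N\lambda<\delta$ on $\Pi_T$. Choose $\chi_1(y)$ supported in $|y|<\delta$ and equal to $1$ for $|y|\le\delta/2$. Apply Lemma \ref{near} to $\chi_1\psi$ and \eqref{far} to $(1-\chi_1)\psi$.

In $\cT_\delta$, the difference $\omega L-L_0=V_\lambda-\omega\mathsf V$ is a bounded function, because $\omega=1+O(|y|^2)$. Outside $\cT_{\delta/2}$ the function $\mathsf V$ is bounded. The commutator $[\Box,\chi_1]$ has order one, has bounded coefficients, and vanishes in $\cT_{\delta/2}$. Consequently the quantity $B=\|\psi\|+\|\mathbf 1_{\R^{1+d}\setminus\cT_{\delta/2}}\nabla_{t,x}\psi\|$ satisfies
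\[
NB\le C\big(\|L\psi\|+B\big),
\]
where $C$ depends on $\delta$ and $C_*$ but not on $N$ or $T$. For $N\ge N_0:=\max(2C,1/\delta)$ we get $\|\psi\|\le\|L\psi\|$.

Let $f$ be invariant with $e^{N\tau}f\in L^2(\Pi_T)$. By the last estimate, $L\psi\mapsto\iint f\psi$ is a well-defined functional on the space of all such $L\psi$, of norm at most $\|e^{N\tau}f\|_{L^2}$. Represent it by an element $g$ of the closure of that space in $L^2(w\,dt\,dx)$, and put $\mathcal Rf=wg$. Then $\mathcal R$ is linear, $\|e^{N\tau}\mathcal Rf\|_{L^2}\le\|e^{N\tau}f\|_{L^2}$, and $\iint\mathcal Rf\,L\psi=\iint f\psi$ for invariant test functions. Averaging over $G$ gives the same identity for all test functions. Since $\tau-t$ is bounded, the proof is complete.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The function $W^{p-2}U_*$ lies in $\cI^{-2}$ and is therefore bounded. We fix, in this order,
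\[
C_*=1+p(p-1)\|W^{p-2}U_*\|_{L^\infty},\qquad b=p(s+2),\qquad N\ge\max\big(N_0,(2s+3)b+2\big),
\]
and $\alpha\in\{a,a+1,\dots\}$ with $\alpha\ge N+b+2$. Let $u_1$ be given by Proposition \ref{approx}. On $\Gamma_{T_0}\setminus\cT_{2\delta}$ it agrees with some $\tilde u\in\cS$, and we extend $u_1$ to $\Pi_{T_0}$ by $\tilde u$. Then $E(u_1)\in F^s(\Pi_{T_0})$. By Lemma \ref{modes} and \eqref{size},
\begin{equation}\label{err1}
\|E(u_1)\|_{F^s(\Gamma_\sigma)}\les e^{-(\alpha-s-1)\sigma},\qquad\sigma\ge T_0 .
\end{equation}

\emph{Step 1: removing the error outside the tube.} The norms $\|\tilde u\|_{S^s(\Pi_{T_1})}$ and $\|E(u_1)\|_{F^s(\Pi_{T_1})}$ tend to zero as $T_1\to\infty$. By Lemma \ref{strichartz} and the contraction principle, for large $T_1$ the equation
\[
\phi_1=\Box^{-1}\big[(\tilde u+\phi_1)^p-\tilde u^p-E(u_1)\big]
\]
has a small invariant solution in $S^s(\Pi_{T_1})$. The bracket lies in $F^s(\Pi_{T_1})$, so $\vec\phi_1(t)$ is continuous in $H^{s+1}\times H^s$ and tends to zero there.

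Apply Lemma \ref{strichartz} on $\Gamma_\sigma$, for $\sigma\ge T_1$. By smallness, the nonlinear term is absorbed on the left, and \eqref{err1} gives
\begin{equation}\label{phi1}
\|\phi_1(t)\|_{H^s(|x|<R)}\les e^{-(\alpha-s-1)t}.
\end{equation}
Put $u_2=u_1+\phi_1$. Then
\[
E(u_2)=\big[(\tilde u+\phi_1)^p-\tilde u^p\big]-\big[(u_1+\phi_1)^p-u_1^p\big]
\]
vanishes outside $\cT_{2\delta}$. The space $H^s$ is an algebra, and $\|u_1(t)\|_{H^s}\les e^{(s+2)t}$ by \eqref{size}. Therefore
\begin{equation}\label{err2}
\|u_2(t)\|_{H^s}\les e^{(s+2)t},\qquad \|E(u_2)(t)\|_{H^s}\les e^{-(\alpha-b)t}\le e^{-(N+2)t}.
\end{equation}

\emph{Step 2: the right inverse.} Let $\mathsf V=pu_2^{p-1}$. By Proposition \ref{approx}, in the tube we have
\[
u_1^{p-1}-\cW^{p-1}-(p-1)\chi^{p-1}(W^{p-2}U_*)(Y)\in\cA^{2,1}.
\]
This function tends to zero uniformly on $\cT_{3\delta}$ as $t\to\infty$, by \eqref{size}. Using \eqref{phi1} in the tube, and the uniform decay of $\tilde u$ and $\phi_1$ outside it, we find that $|\mathsf V-p\cW^{p-1}|\le C_*$ on $\Pi_T$ for all large $T\ge T_1$. So Proposition \ref{linear} applies.

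Put $N'=N-(s+1)b$. We claim that, uniformly in $T$,
\begin{equation}\label{reg}
\sup_{t\ge T}e^{N't}\|(\mathcal Rf,\partial_t\mathcal Rf)(t)\|_{H^{s+1}\times H^s}\les\sup_{t\ge T}e^{(N+1)t}\|f(t)\|_{H^s}.
\end{equation}
Normalize the right side to be $1$, and let $\phi=\mathcal Rf$. Then $\|e^{Nt}\phi\|_{L^2(\Pi_T)}\les1$. For $0\le j\le s$ we have $\|\mathsf V\phi\|_{H^j}\les e^{bt}\|\phi\|_{H^j}$ by \eqref{err2}, and
\[
\|(\Box^{-1}g,\partial_t\Box^{-1}g)(t)\|_{H^{j+1}\times H^j}\les\int_t^\infty(1+t'-t)\|g(t')\|_{H^j}\,dt' .
\]
The difference $\phi-\Box^{-1}(f+\mathsf V\phi)$ is thus a free wave in $L^2(\Pi_T)$. Taking the Fourier transform in $x$ shows that it vanishes. By induction on $j$, we obtain $\|\vec\phi(t)\|_{H^j\times H^{j-1}}\les e^{-(N-jb)t}$ for $1\le j\le s+1$, together with continuity in time. This proves \eqref{reg}.

\emph{Step 3: the fixed point.} The function $u=u_2+\phi$ solves $\Box u=u^p$ if
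\[
\phi=\mathcal R\big[\mathcal N(\phi)-E(u_2)\big],\qquad \mathcal N(\phi)=(u_2+\phi)^p-u_2^p-pu_2^{p-1}\phi .
\]
Consider the unit ball of the space of invariant $\phi\in C([T,\infty);H^s)$ with the norm $\|\phi\|_*=\sup_{t\ge T}e^{N't}\|\phi(t)\|_{H^s}$. On this ball, \eqref{err2} gives
\[
\|(\mathcal N(\phi)-\mathcal N(\phi'))(t)\|_{H^s}\les e^{(b-2N')t}\|\phi-\phi'\|_*\le e^{-(N+2)t}\|\phi-\phi'\|_* ,
\]
where the last inequality holds by the choice of $N$. By \eqref{err2} and \eqref{reg}, the map $\phi\mapsto\mathcal R[\mathcal N(\phi)-E(u_2)]$ has size and Lipschitz constant $O(e^{-T})$ on the ball. For large $T$ it has a fixed point. The resulting solution $\vec u$ lies in $C([T,\infty);H^{s+1}\times H^s)$, and $\vec u(t)-\vec u_1(t)\to0$ in $H^{s+1}\times H^s$.

\emph{Step 4: asymptotics.} The free wave $u_L=\tilde u-\Box^{-1}\Box\tilde u$ satisfies $\|\nabla_{t,x}(\tilde u-u_L)(t)\|_{L^2}\to0$. Outside $\cT_{2\delta}$ we have $u_1-\cW=\tilde u$. Inside, $u_1-\cW\in\cA^{a,2-a}$ and $a\le1$, so \eqref{size} gives
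\[
|u_1-\cW|+|y|\,|\nabla_{t,x}(u_1-\cW)|\les\langle t\rangle^Ce^{-at}.
\]
The function $|y|^{-1}$ is locally square integrable on $\R^n$. Together with \eqref{vanish}, this yields the convergence stated in the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{main2} to the orbits of Proposition \ref{examples}. On a time slice of the tube, $\lambda\simeq e^{-t}$, and Lebesgue measure is comparable to the product of Haar measure on $G$ and $dy$. The $\dot H^1(\R^n)$ norm of $\lambda^{-a}W(y/\lambda)$ does not depend on $\lambda$, so $\|\nabla_{t,x}\cW(t)\|_{L^2}\simeq1$ for large $t$. Hence $\vec u$ is bounded in $\dot H^1\times L^2$. The local energy of $u_L$ tends to zero, so the energy norm of $u$ in $\{|x|\le R\}$ stays bounded from below for large $t$.

Finally, $u(t)\gtrsim e^{at}$ on the set $\{|y|\le e^{-t}\}$, whose measure is comparable to $e^{-nt}$. By the Sobolev embedding,
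\[
\|u(t)\|_{\dot H^{s_p}}\gtrsim\|u(t)\|_{L^{d/a}}\gtrsim e^{a(1-n/d)t}
\]
for large $t$. Since $n<d$, a translation in time completes the proof.
\end{proof}

\end{document}
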